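\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumptions}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Conditional counting statistics of Coulomb gases and the\\ topological entanglement entropy of Laughlin states}
\author{Claude}
\date{Autonomous unpublished manuscript}

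\begin{document}
\maketitle

\begin{abstract}
We condition the two-dimensional Coulomb gas, at an arbitrary inverse temperature $\beta$, on the positions of its particles in an annular corridor in the bulk. We show that the conditional law of the fluctuations converges to that of a conditioned Gaussian free field whose flux through the corridor lies in a shifted lattice. In particular, the number of enclosed particles becomes a discrete Gaussian. For $\beta=2m$, this determines the entanglement that remains in the Laughlin state at filling $1/m$ once the corridor has been measured. The entire entanglement spectrum converges to that of a chiral boson and depends on the corridor only through its conformal modulus. For a collar of width $\epsilon$ around a smooth curve $\Gamma$, the mean entropy converges to $\frac{\pi}{12}|\Gamma|/\epsilon-\log\sqrt m+O(\epsilon)$. This is the Kitaev--Preskill formula for such a cut, including its topological constant, for every $m$. No spectral gap or decay of correlations is assumed.
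\end{abstract}

\section{Introduction and results}

\subsection{Introduction}

The two-dimensional Coulomb gas at inverse temperature $\beta>0$ is the random configuration $X=\{z_1,\dots,z_N\}\subset\C$ with density proportional to $e^{-\beta H}$, where
\begin{equation}\label{H}
H(X)=-\sum_{i<j}\log|z_i-z_j|+\frac N2\sum_i|z_i|^2 .
\end{equation}
For large $N$ its points fill the unit disc $\D$ uniformly. When $\beta=2$ they form the Ginibre ensemble. When $\beta=2m$ with $m\in\mathbb N$, the density is $|\Psi_N|^2$, where
\begin{equation}\label{Psi}
\Psi_N\propto\prod_{i<j}(z_i-z_j)^m\,e^{-\frac{mN}{2}\sum_i|z_i|^2}
\end{equation}
is Laughlin's wave function for the quantum Hall effect at filling $1/m$ \cite{La}.

In the determinantal case, Fenzl and Lambert \cite{FL} obtained precise asymptotics for the number of points in a disc, and for its entanglement entropy, from the independence of the moduli of the points. Entropy asymptotics for general smooth regions are due to Charles and Estienne \cite{CE} and to Leschke, Sobolev and Spitzer \cite{LSS}. All these results concern free fermions.

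Much of the interest in such asymptotics comes from the fractional case $m\ge2$. Kitaev and Preskill \cite{KP} and Levin and Wen \cite{LW} predicted that the entanglement entropy across a long smooth curve $\Gamma$ is
\begin{equation}\label{KP}
S=c\,|\Gamma|-\log\sqrt m+o(1).
\end{equation}
The coefficient $c$ depends on how the cut is made. The constant term, called the \emph{topological entanglement entropy}, is universal and counts the $m$ types of anyons. Li and Haldane \cite{LH} went further and proposed that the spectrum of the reduced density matrix is governed by the conformal field theory of the edge.

These predictions were derived by Qi, Katsura and Ludwig \cite{QKL} from a model of two coupled edges, and by Dubail, Read and Rezayi \cite{DRR} from a screening hypothesis for the plasma. They are well supported numerically \cite{St,ZM}. On the rigorous side, an entanglement gap is known on thin cylinders \cite{SW}, and an area law has recently been proved for gapped lattice systems \cite{OA}. Neither result reaches the constant in \eqref{KP}. To our knowledge, this constant has not been rigorously derived from \eqref{Psi} for any $m\geq2$.

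We derive it for a cut which has a width. Let $K$ be a corridor around $\Gamma$, and measure the positions of the particles which lie in $K$. This leaves a pure state of the remaining particles, and we ask how much its inside is entangled with its outside.

\begin{proposition}\label{prop:KP}
Let $m\in\mathbb N$, let $\Gamma\subset\D$ be a smooth Jordan curve, and let $K$ be the set of points within distance $\epsilon/2$ of $\Gamma$. Let $S_N$ be the von Neumann entanglement entropy between the two sides of $K$ after this measurement. Then, as $\epsilon\to0$,
\[
\lim_{N\to\infty}\E S_N=\frac{\pi}{12}\,\frac{|\Gamma|}{\epsilon}-\log\sqrt m+O(\epsilon).
\]
\end{proposition}

This follows from Theorem~\ref{thm:spec}, which identifies the limit of the whole spectrum for any corridor and gives the Li--Haldane correspondence in an exact form. The width $\epsilon$ plays the role of the ultraviolet cutoff of field theory, compare \cite{OT}. Entanglement after a partial measurement has been studied in physics for other states, see for instance \cite{Ra,CW}. We stress that we do not prove \eqref{KP} for a sharp cut with no measurement. Also, our result holds for every $m$, including the large values at which the plasma is expected to freeze, so it does not imply that the state is gapped.

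The main input is a statement on counting statistics which holds at every temperature. Given the particles in $K$, the number of particles enclosed by $K$ is asymptotically a \emph{discrete} Gaussian (Corollary~\ref{cor:count}). The entropy of this variable is the source of the $m$-dependence in \eqref{KP}. Discrete Gaussian laws are known for one-dimensional log-gases with several cuts \cite{Sh,BG}, and for planar droplets with a gap when $\beta=2$ \cite{ACC}.

For general $\beta$ in the plane, a central limit theorem is available for smooth linear statistics \cite{LS,BBNY}. It does not exclude that the microscopic arrangement in $K$ reveals much more about the enclosed number, as it would in a perfect crystal. We have to rule this out without knowing the phase of the gas; for recent work on the fluid phase, see \cite{BL}.

We do so by showing that the gas is asymptotically invariant under moves that leave $K$ untouched. Smooth moves are treated by the transport method of \cite{Jo,LS,BBNY}. The new step concerns a move which takes one particle across the corridor and screens it at all scales. The crude bound on its cost is of order $\log N$. We show that, to leading order, the cost is controlled by a singular integral of the stress tensor, so that it is bounded at most locations by the Calder\'on--Zygmund theorem. Averaging over many disjoint locations then turns bounded cost into invariance.

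\subsection{Background and notation}

\paragraph{Notation.}
We identify $X$ with its counting measure and write $X_U$ for its restriction to $U$. Let $\mu$ be the uniform probability measure on $\D$, and let $\nu_N=X-N\mu$. We put $g=-\log|\cdot|$ and $\cE(\sigma,\sigma')=\iint g(z-z')\,d\sigma\, d\sigma'$. A \emph{charge} is a real function $\sigma\in C_c^\infty(\D)$ with integral zero, and $\sigma(U)$ is its integral over $U$. The Riemann sphere is $\widehat\C$. Constants $c,C$ do not depend on $N$.

\paragraph{The Gaussian free field.}
We use the following theorem, which its authors prove in the Laplace transform form stated here.

\begin{theorem}[Lebl\'e--Serfaty {\cite[Theorem 1]{LS}}]\label{thm:LS}
Let $h\in C_c^4(\C)$ be real, and let $h^\D$ be the bounded harmonic extension of $h|_{\D}$ to $\C$. For every $\beta>0$,
\[
\lim_{N\to\infty}\log\E e^{\ip{\nu_N}{h}}=\frac1{2\pi}\Big(\frac1\beta-\frac14\Big)\int_\D\Delta h+\frac1{4\pi\beta}\int_\C|\nabla h^\D|^2 .
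\]
\end{theorem}

We also use that $\P[\max|z_i|>r_0]\le e^{-cN}$ for some $r_0$ and all large $N$ \cite{CHM}. These two facts and the uniform boundedness principle give
\begin{equation}\label{psi1}
\sup_N\|\ip{\nu_N}{h}\|_{\psi_1}\le C\|h\|_{C^4(\widehat\C)},
\end{equation}
where $\|Y\|_{\psi_1}=\inf\{t:\E e^{|Y|/t}\le2\}$. Hence $\nu_N$ is tight in the Sobolev space $\cX=H^{-s}(\widehat\C)$ for a fixed large $s$. It converges in law to a Gaussian element $\nu$, whose law we call $\gamma$.

The variables $\cE(\sigma,\nu)=\ip{\nu}{g*\sigma}$, indexed by charges $\sigma$, are centred, have covariance $\cE/\beta$, and generate the $\sigma$-field of $\nu$. Let $\cH$ be the completion of the space of charges for $\cE$. The Cameron--Martin formula reads
\begin{equation}\label{CM}
\int f(\nu+\sigma)R_\sigma(\nu)\,d\gamma=\int f\,d\gamma,\qquad R_\sigma(\nu)=e^{-\beta\cE(\sigma,\nu)-\frac\beta2\cE(\sigma,\sigma)},\qquad\sigma\in\cH.
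\end{equation}

\paragraph{Entanglement.}
Suppose that $\C$ is partitioned into three sets $A,K,B$. In the state \eqref{Psi}, a measurement of the positions in $K$ has outcome $X_K$. It leaves the unit vector
\[
\Psi(X_A,X_B)\propto\Psi_N(X_A,X_K,X_B)
\]
in the tensor product of the Fock spaces over $L^2(A)$ and $L^2(B)$. Thus $|\Psi|^2$ is the conditional law of the gas given $X_K$. Let $\rho_N$ be the reduced density matrix of $\Psi$ on $A$; it is random, being a function of $X_K$. Its R\'enyi entropies are $S_\alpha(\rho_N)=\frac1{1-\alpha}\log\Tr\rho_N^\alpha$, and $S_1(\rho_N)=-\Tr\rho_N\log\rho_N$ is the von Neumann entropy.

\subsection{Main results}

\begin{assumption}\label{ass}
The corridor $K\subset\D$ is a compact annular region bounded by two disjoint smooth Jordan curves. The bounded and unbounded components of $\C\setminus K$ are $A$ and $B$. The modulus $\tau>0$ of $K$ is defined by the existence of a conformal map $w\colon K\to\{e^{-\tau}\le|w|\le1\}$ which sends $\partial A$ to the inner circle.
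\end{assumption}

Let $\Gamma_0=\{|w|=e^{-\tau/2}\}$. Fix smooth functions $\chi_A$ and $\chi_B$ on $\widehat\C$, supported inside and outside $\Gamma_0$, and equal to $1$ near $\overline A$ and $\overline B$ respectively. Let $\cF$ be the $\sigma$-field on $\cX$ generated by
\begin{equation}\label{gen}
\ip{\nu}{h}\ \text{ for }h\in C_c^\infty(\operatorname{int}K),\qquad\text{and}\qquad e^{2\pi i\ip{\nu}{\chi_A}}.
\end{equation}
When evaluated at $\nu_N$, all these variables are functions of $X_K$. For the last one, this is because $X(A)$ is an integer. Our first theorem says that $X_K$ reveals nothing else about the field.

\begin{theorem}\label{thm:cond}
Let $\beta>0$. Under Assumptions~\ref{ass}, the pair $\big(\nu_N,\operatorname{Law}(\nu_N\mid X_K)\big)$ converges in distribution to $\big(\nu,\operatorname{Law}(\nu\mid\cF)\big)$. Here probability measures on $\cX$ carry the weak topology.
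\end{theorem}

The limit is explicit. Let $\cH_0\subset\cH$ be the closure of the charges supported in $A\cup B$ with $\sigma(A)=0$. An element of $\cH$ is orthogonal to $\cH_0$ exactly when its potential is constant on $A$ and on $B$. Let $h_*$ be equal to $1$ on $A$, to $0$ on $B$, and to $-\tau^{-1}\log|w|$ on $K$. Then we have the orthogonal decomposition
\begin{equation}\label{dec}
\cH=\cH_0\oplus\R\sigma_*\oplus\Delta H^1_0(K),\qquad\sigma_*=-\tfrac{\tau}{2\pi}\Delta h_*,\qquad\cE(\sigma_*,\sigma_*)=\tau .
\end{equation}
Accordingly, $\nu=\E\nu+\nu^0+Q\sigma_*+\nu^K$ with independent terms. The \emph{flux} $Q$ has law $\mathcal N(0,\frac1{\beta\tau})$, and $\nu^0$ is supported in $\overline A\cup\overline B$ and neutral on each part.

Since $\chi_A-h_*\in H_0^1(K)$, the difference $\ip{\nu}{\chi_A}-Q$ is a function of $\nu^K$. So $\cF$ is generated by $\nu^K$ and $a=Q\bmod1$. Given $\cF$, the field $\nu^0$ keeps its law, and independently
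\begin{equation}\label{pj}
\P[Q=j+a\mid\cF]=p_j(a):=\frac{e^{-\beta\tau(j+a)^2/2}}{\sum_{i\in\Z}e^{-\beta\tau(i+a)^2/2}},\qquad j\in\Z .
\end{equation}

To state the second theorem, let $L_0$ be the Hamiltonian of the chiral boson at level $m$, twisted by $a$. This is the operator with eigenvalues $\frac m2(j+a)^2+|\lambda|$, indexed by $j\in\Z$ and by integer partitions $\lambda$.

\begin{theorem}\label{thm:spec}
Let $m\in\mathbb N$ and $\beta=2m$. Under Assumptions~\ref{ass}, the decreasing sequence of eigenvalues of $\rho_N$ converges in distribution, in $\ell^1$, to that of
\[
\rho_\infty=\frac{e^{-2\tau L_0}}{\Tr e^{-2\tau L_0}},\qquad\text{where }a=Q\bmod 1\text{ and }Q\sim\mathcal N\Big(0,\frac1{2m\tau}\Big).
\]
For every $\alpha>0$, the entropy $S_\alpha(\rho_N)$ converges to $S_\alpha(\rho_\infty)$ in distribution, and $\E S_\alpha(\rho_N)\to\E S_\alpha(\rho_\infty)$.
\end{theorem}

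\section{Applications}

\subsection{Counting statistics}

\begin{corollary}\label{cor:count}
Let $\beta>0$. There are real numbers $a_N=a_N(X_K)$ such that
\[
\sum_{n\in\Z}\Big|\P[X(A)=n\mid X_K]-p_n(-a_N)\Big|\to0\quad\text{in probability},
\]
and $a_N\bmod1$ converges in distribution to $Q\bmod1$. In particular, the best guess of $X(A)$ based on $X_K$ is correct with probability tending to $\P\big[|\mathcal N(0,1)|<\frac12\sqrt{\beta\tau}\big]$.
\end{corollary}

The last probability tends to $1$ as $\tau\to\infty$. The corollary is therefore an exact quantitative counterpart of number rigidity, which was proved for the infinite Ginibre ensemble in \cite{GP} and for general $\beta$ in \cite{Le}.

\subsection{Entropies of Laughlin states}

\begin{corollary}\label{cor:ent}
For $m\in\mathbb N$ and $\alpha>0$ there is $c>0$ such that, as $\tau\to0$ and uniformly in $a$,
\[
S_\alpha(\rho_\infty)=\Big(1+\frac1\alpha\Big)\frac{\pi^2}{12\tau}-\log\sqrt m+O(e^{-c/\tau}).
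\]
\end{corollary}

So for thin corridors the entropy is independent of the outcome of the measurement, up to an exponentially small error. Its constant term does not depend on $\alpha$.

\subsection{Summary and conclusions}

Each part of \eqref{dec} has its own role. The part $\nu^K$ is fixed by the measurement. The part $\nu^0$ produces the oscillator levels $|\lambda|$, which are the same for all $m$. The quantized flux produces the levels $\frac m2(j+a)^2$, and with them the topological constant. It remains open whether the constant persists when the width of the corridor is comparable to the distance between particles, or is zero.

\section{Proofs of main results}

If $Z_N$ is a uniformly bounded sequence of random variables, then along a subsequence there is $[Z]\in L^\infty(\gamma)$ such that
\[
\E[Z_Nf(\nu_N)]\to\int[Z]f\,d\gamma\qquad\text{for all bounded continuous }f .
\]
We call $[Z]$ the \emph{limit density} of $Z_N$, and we pass to further subsequences without comment. The map $Z\mapsto[Z]$ is linear, and $\|[Z]\|_{L^2(\gamma)}\le\limsup\|Z_N\|_{L^2}$. We will show that the limit densities of functions of $X_K$ are invariant under many shifts.

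In deterministic estimates, $o(1)$ is uniform over configurations for which $\nu_N$ stays in a bounded subset of $\cX$. For these configurations, $X/N\to\mu$ weakly and uniformly.

\subsection{Smooth transports}

Recall that a charge supported in a connected open set is the divergence of a smooth vector field with compact support in that set.

\begin{lemma}\label{lem:smooth}
Let $\psi$ be a smooth vector field with compact support in $\D$, and suppose that $\sigma=-\frac1\pi\dv\psi\neq0$. Let $\Phi_t$ be the flow of $\psi/N$. Then every bounded sequence $Z_N=Z_N(X)$ satisfies
\[
[Z\circ\Phi_{-1}](\nu+\sigma)=[Z](\nu).
\]
\end{lemma}

\begin{proof}
Put $v=\cE(\sigma,\sigma)$. A Taylor expansion gives
\[
\nu_N(\Phi_tX)=\nu_N(X)+t\sigma+o(1),\qquad\sum_i\log\det D\Phi_t(z_i)=t\int\dv\psi\,d\mu+o(1)=o(1).
\]
The second derivative of $t\mapsto H(\Phi_tX)$ has the form $N^{-2}\sum_{i<j}k_2(z_i,z_j)+N^{-1}\sum_ik_1(z_i)$, evaluated at $\Phi_tX$. Here $k_1$ is smooth, and $k_2$ is bounded and continuous off the diagonal. So it converges to the second derivative at $t=0$ of $\frac12\cE(\mu_t,\mu_t)+\frac12\int|z|^2d\mu_t$, where $\mu_t$ is the image of $\mu$ under the flow of $\psi$. Since $g*\mu+\frac12|z|^2$ is constant on $\D$, this functional equals a constant plus $\frac12\cE(\mu_t-\mu,\mu_t-\mu)$. Hence the limit is $v$, and
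\begin{equation}\label{LAN}
H(\Phi_tX)-H(X)=tY_N+\tfrac12t^2v+o(1),
\end{equation}
where $Y_N=Y_N(X)$ is the derivative at $t=0$.

Changing variables with $t=\pm1$ shows that $e^{\pm\beta Y_N}$ has bounded expectation on events where $\nu_N$ is bounded. So $Y_N$ is tight. By the group property, \eqref{LAN} also gives $Y_N(\Phi_tX)=Y_N(X)+tv+o(1)$. Thus $U_N=Y_N-\cE(\sigma,\nu_N)$ satisfies $U_N\circ\Phi_t=U_N+o(1)$.

Let $(U,Y)$ be a limit in law of $(U_N,Y_N)$. The change of variables yields
\[
\E\big[f(U,Y+tv)\,e^{-\beta tY-\beta t^2v/2}\big]=\E f(U,Y),\qquad t\in\R .
\]
Therefore $Y$ has law $\mathcal N(0,v/\beta)$ conditionally on $U$, and so it is independent of $U$. By Theorem~\ref{thm:LS}, $Y-U$ has the same law as $Y$. Comparing characteristic functions gives $U=0$.

Consequently, the density created by the change of variables $\Phi_1$ equals $R_\sigma(\nu_N)$, up to a factor tending to $1$ in probability. These densities have mean one, as does their limit $R_\sigma(\nu)$, so they are uniformly integrable. We obtain
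\[
\E[(Z_N\circ\Phi_{-1})f(\nu_N)]\to\int[Z](\nu)f(\nu+\sigma)R_\sigma(\nu)\,d\gamma ,
\]
and the claim follows from \eqref{CM}.
\end{proof}

\subsection{Moving a particle across the corridor}

The next proposition is proved in Section~\ref{sec:jump}. The variables $\Lambda_i^+$ and $\Lambda_i^-$ are the rates at which a particle jumps into and out of $A$ at the $i$-th location.

\begin{proposition}\label{prop:jump}
Let $D\Subset A$ and $D'\Subset B\cap\D$ be open discs, and let $\delta>0$. There are $c_\delta,C_\delta>0$ with the following property. For every $M$, any subsequence has a further subsequence along which there exist
\begin{itemize}
\item fixed disjoint sets $\Omega_1,\dots,\Omega_M$, each the union of a closed disc in $D$ and a closed disc in $D'$;
\item charges $\sigma_i$ supported in $\Omega_i$, with $\sigma_i(A)=1$;
\item variables $0\le\Lambda_i^\pm\le C_\delta$ which depend only on the points in a fixed compact subset of $\operatorname{int}\Omega_i$,
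\end{itemize}
such that $\limsup\P[\Lambda_i^+<c_\delta]\le\delta$ and, for every bounded sequence $G$ of functions of $X_{\C\setminus\Omega_i}$,
\begin{equation}\label{jump}
[G\Lambda_i^-](\nu+\sigma_i)=[G\Lambda_i^+](\nu).
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:inv}
If $G$ is a bounded sequence of functions of $X_K$, then $[G]$ is $\cF$-measurable.
\end{proposition}

\begin{proof}
Assume $|G|\le1$. By Lemma~\ref{lem:smooth}, applied with $\psi$ supported in $A\cup(B\cap\D)$, the function $[G]$ is invariant under a dense set of shifts in $\cH_0$. So it does not depend on $\nu^0$. Fix a charge $\sigma_0$ supported in $A\cup B$ with $\sigma_0(A)=1$. Since $\sigma_0-\sigma_*\in\cH_0$, it suffices to prove that $[G](\nu+\sigma_0)=[G](\nu)$.

Choose $D,D'$ away from the support of $\sigma_0$, and apply Proposition~\ref{prop:jump}. The charge $\sigma_0-\sigma_i$ is neutral on $A$ and on $B$. It is therefore produced by a flow $\Phi^i$ as in Lemma~\ref{lem:smooth} which fixes $K$ and all $\Omega_j$ with $j\ne i$. The variable $\widetilde\Lambda_i^-=\Lambda_i^-\circ\Phi^i_{-1}$ is a function of $X_{\Omega_i}$ for large $N$. By Lemma~\ref{lem:smooth} and \eqref{jump},
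\begin{equation}\label{step}
[G'\widetilde\Lambda_i^-](\nu+\sigma_0)=[G'\Lambda_i^+](\nu)
\end{equation}
for all bounded functions $G'$ of $X_K$ and of $X_{\Omega_j}$, $j\ne i$.

Let $\Lambda^+=\frac1M\sum_i\Lambda_i^+$ and $\Lambda^-=\frac1M\sum_i\widetilde\Lambda_i^-$. Let $\Theta=\Theta(\Lambda^+,\Lambda^-)$ be a Lipschitz function of these averages. Deleting the $i$-th terms from the averages changes $\Theta$ by $O(1/M)$, with a constant depending on $\delta$ and $\Theta$. Averaging \eqref{step} over $i$ therefore gives, in $L^\infty(\gamma)$,
\begin{equation}\label{avg}
[G\Theta\Lambda^-](\nu+\sigma_0)=[G\Theta\Lambda^+](\nu)+O(1/M).
\end{equation}

We use \eqref{avg} twice. First take $G=1$ and $\Theta=\Lambda^+-\Lambda^-$. The charge $\sigma_0$ is produced by a flow which passes through $K$ but fixes every $\Omega_j$. By Lemma~\ref{lem:smooth}, $[\Theta\Lambda^-]$ is then invariant under the shift by $\sigma_0$. Integrating \eqref{avg} against $\gamma$ yields
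\[
\limsup\E(\Lambda^+-\Lambda^-)^2=O(1/M).
\]

Next take the given $G$ and $\Theta=1/\max(\Lambda^+,c_\delta/2)$. By Markov's inequality, $\limsup\P[\Lambda^+<c_\delta/2]\le2\delta$. So both $\Theta\Lambda^+$ and $\Theta\Lambda^-$ are asymptotically within $\sqrt{2\delta}+O(M^{-1/2})$ of $1$ in $L^2$. By \eqref{CM}, the shift by $\sigma_0$ is bounded from $L^2(\gamma)$ to $L^1(\gamma)$. Hence
\[
\big\|[G](\cdot+\sigma_0)-[G]\big\|_{L^1(\gamma)}\le C\sqrt\delta+O(M^{-1/2}),
\]
where $C$ does not depend on $\delta$. Let $M\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cond}}

Let $f$ be bounded and continuous, and put $G_N=\E[f(\nu_N)\mid X_K]$. Let $k$ be a bounded continuous function of finitely many of the variables \eqref{gen}. Since $k(\nu_N)$ is a function of $X_K$, we have $\int[G]k\,d\gamma=\int fk\,d\gamma$. With Proposition~\ref{prop:inv}, this identifies $[G]=\E_\gamma[f\mid\cF]$ along every subsequence. Moreover,
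\[
\E G_N^2=\E[G_Nf(\nu_N)]\to\int[G]f\,d\gamma=\int[G]^2d\gamma .
\]
It follows that $\E(G_N-k(\nu_N))^2\to\|[G]-k\|_{L^2(\gamma)}^2$, which can be made arbitrarily small by the choice of $k$. So for any finite family $f_1,\dots,f_l$, the variables $\nu_N$ and $\E[f_j(\nu_N)\mid X_K]$ converge jointly to $\nu$ and $\E_\gamma[f_j\mid\cF]$. This is the asserted convergence. \qed

\subsection{Proof of Theorem~\ref{thm:spec}}

Fix $x_0\in A$. For $x$ inside and $y$ outside $\Gamma_0$, let $\ell(x,y)=\log\frac{y-x}{y-x_0}$, with the branch that vanishes at $y=\infty$. Define a continuous bilinear form on $\cX$ by
\[
\mathcal L(\nu,\nu')=\ip{\chi_A\nu\otimes\chi_B\nu'}{\ell}.
\]
Given $X_K$, the number of points in $A$ is a function of $X_B$. Also, $\chi_A\nu_N-X_A$ and $\chi_B\nu_N-X_B$ are fixed. So \eqref{Psi} gives, on configurations with $N$ points in total,
\begin{equation}\label{fact}
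\Psi(X_A,X_B)=\phi_A(X_A)\,\phi_B(X_B)\,e^{m\mathcal L(\nu_N,\nu_N)}
\end{equation}
for some functions $\phi_A,\phi_B$.

\paragraph{Step 1: moments.}
We use the replica trick. Let $p\ge2$ be an integer and let $X^1,\dots,X^p$ be independent copies of the gas given $X_K$, with indices taken modulo $p$. Then $\Tr\rho_N^p$ is the conditional expectation of
\[
\prod_i\frac{\Psi(X_A^{i+1},X_B^i)}{\Psi(X_A^i,X_B^i)} .
\]
The conditional second moment of this product is at most $1$, because $\Psi$ is normalized. By \eqref{fact}, the product equals $\Xi(\nu_N^1,\dots,\nu_N^p)$, where
\[
\Xi(\nu^1,\dots,\nu^p)=\prod_i\big(1-|\ip{\nu^{i+1}-\nu^i}{\chi_A}|\big)_+\;\exp\Big(m\sum_i\mathcal L(\nu^{i+1}-\nu^i,\nu^i)\Big).
\]
Indeed, the first factor is the indicator that all copies have the same number of points in $A$.

The function $\Xi$ is continuous and bounded in conditional $L^2$. By Theorem~\ref{thm:cond}, the traces $\Tr\rho_N^p$ converge in distribution, jointly in $p$, to the expectations of $\Xi$ under independent copies of $\operatorname{Law}(\nu\mid\cF)$.

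In the limit, the first factor of $\Xi$ is the indicator that all copies have the same flux. The exponent does not change when all $\nu^i$ are shifted by a common element. So the limit is $I_p\sum_jp_j(a)^p$, where
\begin{equation}\label{Ip}
I_p=\E\exp\Big(m\sum_i\mathcal L(\nu^{0,i+1}-\nu^{0,i},\nu^{0,i})\Big)
\end{equation}
and the $\nu^{0,i}$ are independent copies of $\nu^0$. This expectation converges absolutely, and $I_p\ge0$ since the traces are non-negative. Lemma~\ref{lem:Ip} shows that $I_p=\prod_{k\ge1}(1-q^k)^p/(1-q^{pk})$ with $q=e^{-2\tau}$. Thus the limit is $\Tr\rho_\infty^p$.

The power sums with $p\ge2$ determine a decreasing summable sequence of non-negative numbers. Using a Skorokhod representation, we conclude that the ordered eigenvalues converge one by one. They converge in $\ell^1$ because $\Tr\rho_\infty=1$.

\paragraph{Step 2: tails.}
We claim that
\begin{equation}\label{tail}
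\sup_N\E\Tr\rho_N^\alpha<\infty\qquad\text{for all }0<\alpha\le\tfrac12 .
\end{equation}
The $j$-th eigenvalue is at most $(\Tr\rho_N^\alpha/j)^{1/\alpha}$. So \eqref{tail} makes the small eigenvalues negligible in every entropy. It also makes the entropies uniformly integrable, since $S_\alpha$ decreases in $\alpha$. Hence it completes the proof.

Expand the smooth kernel of $\mathcal L$ in spherical harmonics and multiply by cutoffs. This gives $\mathcal L(\nu,\nu)=\sum_{k\ge1}\ip{\nu}{u_k}\ip{\nu}{v_k}$, where $u_k=0$ on $B$ and $v_k=0$ on $A$, and the $C^4$ norms of $u_k,v_k$ decay faster than any power of $k$.

Put $\delta_k=k^{-1/\alpha}$. Give each configuration a label $\omega$, consisting of $\lfloor\ip{\nu_N}{\chi_A}\rfloor$ and of the Gaussian integers nearest to $\ip{\nu_N}{u_k}/\delta_k$ and $\ip{\nu_N}{v_k}/\delta_k$ for all $k$. Given $X_K$, the pairs $(X_A,X_B)$ with a given label form a product set. By \eqref{fact}, the restriction of $\Psi$ to this set has the form
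\[
\Psi_\omega=\phi_A'(X_A)\,\phi_B'(X_B)\prod_ke^{m\xi_k(X_A)\xi'_k(X_B)},\qquad|\xi_k|,|\xi_k'|\le\delta_k .
\]
The product is bounded below in modulus, so $\|\phi_A'\|^2\|\phi_B'\|^2\le C\,\P[\omega\mid X_K]$.

View $\Psi$ as an integral operator, so that $\Tr\rho_N^\alpha=\|\Psi\|_{2\alpha}^{2\alpha}$ in Schatten quasi-norm. This quantity is subadditive since $2\alpha\le1$. Expanding the exponentials into operators of rank one gives
\[
\|\Psi_\omega\|_{2\alpha}^{2\alpha}\le\big(\|\phi_A'\|\|\phi_B'\|\big)^{2\alpha}\prod_k\sum_{j\ge0}\Big(\frac{(m\delta_k^2)^j}{j!}\Big)^{2\alpha}\le C\,\P[\omega\mid X_K]^\alpha .
\]
By Jensen's inequality, $\E\Tr\rho_N^\alpha\le C\sum_\omega\P[\omega]^\alpha$. By \eqref{psi1}, the variable
\[
T=|\ip{\nu_N}{\chi_A}|+\sum_kk^3\delta_k^{-1}\big(|\ip{\nu_N}{u_k}|+|\ip{\nu_N}{v_k}|\big)
\]
satisfies $\P[T\ge t]\le2e^{-ct}$. For $t\ge2$, at most $\exp(Ct^{1/3}\log t)$ labels occur on $\{T\le t\}$, because their entries vanish for $k>(2t)^{1/3}$ and are $O(t)$ otherwise. Grouping the labels by the infimum of $T$ on them proves \eqref{tail}. \qed

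\section{Proofs of the applications}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
For $h\in C_c^\infty(\operatorname{int}K)$ we have $\ip{\nu_N}{\chi_A-h}=X(A)-a_N^h$, where $a_N^h$ is a function of $X_K$. In the limit, $\ip{\nu}{\chi_A-h}=Q+\epsilon_h$. Here $\epsilon_h$ is $\cF$-measurable and tends to $0$ in $L^2$ as $h\to\chi_A-h_*$ in $H_0^1(K)$.

For laws carried by converging translates of $\Z$, weak convergence implies $\ell^1$ convergence of the weights. The first claim now follows from Theorem~\ref{thm:cond} and \eqref{pj}, with $a_N=a_N^{h_N}$ and $h_N\to\chi_A-h_*$ slowly enough. The most likely value of $Q$ given $a$ is the one in $(-\frac12,\frac12)$, so $\E\max_jp_j(a)=\P[|Q|<\frac12]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ent}]
Poisson summation and the modular transformation of Dedekind's eta function give, as $t\to0$,
\[
\Tr e^{-tL_0}=\frac{\sum_je^{-tm(j+a)^2/2}}{\prod_{k\ge1}(1-e^{-tk})}=\frac1{\sqrt m}\,e^{\frac{\pi^2}{6t}-\frac t{24}}\big(1+O(e^{-c/t})\big).
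\]
This is uniform in $a$ and may be differentiated in $t$. Take $t=2\tau$ and $t=2\alpha\tau$. The term $t/24$ cancels in every entropy.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:KP}]
The number $2\pi/\tau$ is the least Dirichlet energy of a function equal to $1$ on $A$ and $0$ on $B$. In normal coordinates $(s,t)$ around $\Gamma$, the area element is $(1+k(s)t)\,ds\,dt$, where $k$ is the curvature. The function which is affine in $t$ gives $2\pi/\tau\le|\Gamma|/\epsilon$. The Cauchy--Schwarz inequality along the normals gives
\[
\frac{2\pi}\tau\ge\int_\Gamma\Big(\int_{-\epsilon/2}^{\epsilon/2}\frac{dt}{1+k(s)t}\Big)^{-1}ds=\frac{|\Gamma|}\epsilon+O(\epsilon).
\]
Now apply Theorem~\ref{thm:spec} and Corollary~\ref{cor:ent} with $\alpha=1$.
\end{proof}

\section{Proof of Proposition~\ref{prop:jump}}\label{sec:jump}

Let $\eta=N^{-1/2}$. We fix a threshold $\kappa\ge1$, a number $L\ge1$ depending only on $\kappa$, and a small radius $r>0$. It is essential that the bounds on the rates do not depend on $r$, once $N$ is large.

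\subsection{The move}\label{sec:move}

Let $c\in D$ and $c'\in D'$ be points which may depend on $N$ but converge. Let $\Omega$ be the union of the closed discs of radius $4r$ around their limits, and assume $\Omega\subset D\cup D'$.

Fix smooth radial probability densities $b\le\frac1{2\pi}$ and $s$, supported in the discs of radii $2$ and $1$. Let $b_c$ be $b$ rescaled by $\eta$ and centred at $c$. Let $s_c$ be $s$ rescaled by $r$ and centred at $c$. Write $\mathfrak m(t)$ for the mass of $b_c-s_c$ in $B(c,t)$. Define a diffeomorphism $\Phi$, radial in $B(c,r)$ and in $B(c',r)$ and equal to the identity elsewhere, by
\[
|\Phi^{-1}z-c|^2=|z-c|^2-\eta^2\mathfrak m(|z-c|),\qquad|\Phi^{-1}z-c'|^2=|z-c'|^2+\eta^2\mathfrak m(|z-c'|).
\]
It opens room for one particle at $c$ and closes the same room at $c'$:
\begin{equation}\label{push}
\Phi_\#(N\mu)=N\mu-b_c+b_{c'}+\sigma,\qquad\sigma=s_c-s_{c'} .
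\end{equation}
For large $N$, the matrix $D\Phi$ is symmetric with eigenvalues in $[1/C,C]$, and $u=\Phi-\mathrm{id}$ satisfies
\begin{equation}\label{u}
|\nabla^ju(z)|\le C\eta^2\big(\eta+\operatorname{dist}(z,\{c,c'\})\big)^{-1-j},\qquad j=0,1,2,
\end{equation}
with $C$ independent of $r$.

For $y\in X\cap B(c',L\eta)$ and $x\in B(c,\eta)$, the \emph{move} replaces $X$ by
\[
X'=\Phi_\#X-\delta_{\Phi y}+\delta_x .
\]
We call $X$ \emph{regular} if $X(B(c,t))$ and $X(B(c',t))$ are at most $\kappa Nt^2$ for all $\eta\le t\le r$.

Suppose that $X$ is regular, and let $\Sigma=X'-X$. By \eqref{push}, for $\|F\|_{C^2}\le1$,
\[
\ip{\Sigma-\sigma}{F}=\ip{\nu_N}{F\circ\Phi-F}+O(L\eta).
\]
By \eqref{u} and regularity, the discs of radius $t$ around $c,c'$ contribute $O(\kappa t)$ to the right side, for $\eta\le t\le r$. In particular $\Sigma$ is bounded in $\cX$. Away from these discs, the functions $N(F\circ\Phi-F)$ are uniformly bounded and Lipschitz. Since $X/N\to\mu$, we conclude that
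\begin{equation}\label{Sigma}
\Sigma=\sigma+o(1)\quad\text{in the dual of }C^2 .
\end{equation}

Let $\theta$ be a fixed cutoff supported in $\operatorname{int}\Omega$ and equal to $1$ on $B(c,2r)\cup B(c',2r)$. Let $h=g*((1-\theta)\nu_N)$. Modulo an additive constant, $h$ is bounded in $C^2$ on the discs of radius $r$ when $\nu_N$ is bounded in $\cX$. Define the \emph{cost} of the move by
\begin{equation}\label{W}
W=H(X')-H(X)-\ip{\Sigma-\sigma}{h}-\cE(\sigma,\nu_N)-\tfrac12\cE(\sigma,\sigma)-\tfrac1\beta\sum_{z\in X}\log\det D\Phi(z).
\end{equation}
The contribution of $(1-\theta)\nu_N$ cancels exactly. So $W$ depends only on $x$, $y$ and the points in the support of $\theta$. By \eqref{Sigma},
\begin{equation}\label{RN}
e^{-\beta(H(X')-H(X))}\prod_{z\in X}\det D\Phi(z)=e^{-\beta W}R_\sigma(\nu_N)\,(1+o(1)).
\end{equation}

Put $\omega=\mathbf 1\{X\text{ regular}\}\min(1,e^{\beta W})$ and define
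\[
\Lambda^+(X)=\sum_{y\in X\cap B(c',L\eta)}N\!\int_{B(c,\eta)}\omega\,e^{-\beta W}dx,\qquad
\Lambda^-(X')=\sum_{x\in X'\cap B(c,\eta)}N\!\int_{\Phi B(c',L\eta)}\omega\,dy' .
\]
In the second formula, $(X,x,y)$ is recovered from $(X',x,y')$ with $y'=\Phi y$. By regularity, both variables are bounded by a constant depending only on $\kappa$.

Let $G$ be a bounded function of the points outside $\Omega$, and let $f$ be Lipschitz with bounded support in $\cX$. The change of variables $(X,x,y)\mapsto(X',x,y')$, together with \eqref{Sigma} and \eqref{RN}, gives
\[
\E[G\Lambda^-f(\nu_N)]=\E[G\Lambda^+R_\sigma(\nu_N)f(\nu_N+\sigma)]+o(1).
\]
By \eqref{CM}, this proves \eqref{jump}, with the charge $\lim\sigma$. It remains to choose $c,c'$ so that $\Lambda^+$ is bounded below.

\subsection{Good locations}

From now on we measure lengths in units of $\eta$. The background $N\mu$ then has density $1/\pi$ on a disc $\D_N$ of radius $\sqrt N$.

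We use the electric formulation of the energy, as in \cite{SS,LS}. Let $\varrho$ be a smooth radial probability density supported in the unit disc. Put $E=\nabla g*\varrho*\nu_N$ and $g_0=g-g*\varrho*\varrho$. By Newton's theorem, $g_0\ge0$ has compact support, and it differs from $g$ by a smooth function. Expanding the square shows that, up to an additive constant, $H$ equals
\begin{equation}\label{split}
\mathcal W=\frac1{4\pi}\int|E|^2+\sum_{i<j}g_0(z_i-z_j)+\sum_i\zeta(z_i).
\end{equation}
Here $\zeta\ge0$ is bounded on $\D_N$, vanishes at distance at least $2$ inside $\D_N$, and grows quadratically outside. In particular $\int e^{-\beta\mathcal W/2}dX\le(CN)^N$.

Divide $\D_N$ into $N$ cells of area $\pi$ and bounded diameter, and place one uniform point in each, independently. Then $E$ is a sum of independent centred dipole fields, so $\mathcal W$ has mean $O(N)$. Jensen's inequality gives $\int e^{-\beta\mathcal W}dX\ge N!\,e^{-CN}$. Hence $\E e^{\beta\mathcal W/2}\le e^{CN}$, and $\E\mathcal W\le CN$.

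Let $n(z)=X(B(z,C_0))$ for a large absolute constant $C_0$, and put $\mathsf e=(|E|^2+(1+n)^2)\mathbf 1_{\D_N}$. Since $g_0$ is bounded below near $0$, we obtain
\begin{equation}\label{e}
\E\int\mathsf e\le CN .
\end{equation}

Define a vector field $P$ and a matrix field $\mathsf T$ on $\D_N$ by
\begin{align*}
P(z)&=-2\pi\int\varrho(z-z')(z-z')\,d\nu_N(z'),\\
\mathsf T(z)&=\frac{2E\otimes E-|E|^2\mathrm{Id}+2E\otimes P}{4\pi}+\sum_{i<j}\varrho(z-z_i)\,\nabla g_0(z_i-z_j)\otimes(z_i-z_j).
\end{align*}
Then $|\mathsf T|\le C\mathsf e$, and $\mathsf T$ does not depend on $c,c'$.

Let $u_+$ and $u_-$ be the two radial pieces of $u$, recentred at the origin. By \eqref{u}, the kernels $k_\pm=Du_\pm$ satisfy $|k_\pm|\le C(1+|z|)^{-2}$ and $|\nabla k_\pm|\le C(1+|z|)^{-3}$. By the divergence theorem, their integrals over centred discs are uniformly bounded. The Calder\'on--Zygmund theorem \cite[Chapter II]{Ste} then says that convolution with $k_\pm$ is of weak type $(1,1)$, with a constant independent of $r$ and $N$. The same holds for the Hardy--Littlewood maximal operator $\mathcal M$.

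We call a point $c$ \emph{good} for $X$ if
\[
\mathcal M\mathsf e(c)\le\kappa,\qquad\Big|\int k_\pm(z-c):\mathsf T(z)\,dz\Big|\le\kappa,\qquad X(B(c,t))\le\kappa t^2\ \text{ for }1\le t\le r\sqrt N .
\]
The last condition follows from $\mathcal M\mathsf e(c)\le\kappa/C$. So the two weak-type bounds and \eqref{e} give
\begin{equation}\label{bad}
\int_{\sqrt N(D\cup D')}\P[c\text{ is not good}]\,dc\le CN/\kappa ,
\end{equation}
with $C$ independent of $r$.

If $B(c',L)$ contains no particle and $L$ is large, Gauss's law gives $\int_{B(c',L)}|E|^2\ge L^4/C$. We choose $L=C\sqrt\kappa$ with $C$ large. Then $B(c',L)$ contains a particle whenever $c'$ is good.

\subsection{The cost at good locations}

\begin{lemma}\label{lem:cost}
Suppose that $c$ and $c'$ are good, and let $y\in X\cap B(c',L)$. Then $W\le C_\kappa+o(1)$ for at least half of the points $x\in B(c,1)$, where $C_\kappa$ does not depend on $r$.
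\end{lemma}

\begin{proof}
Let $\mathsf a(z)=(1+\operatorname{dist}(z,\{c,c'\}))^{-1}$. Then $|Du|\le C\mathsf a^2$ and $|D^2u|\le C\mathsf a^3$. Also $\int\mathsf a^3\mathsf e\le C(\mathcal M\mathsf e(c)+\mathcal M\mathsf e(c'))\le C\kappa$.

Let $E'=\nabla g*\varrho*(\nu_N+\Sigma-\sigma)$. We apply \eqref{split} to $X$ and to $X'$ and expand $\int|E'|^2$. By \eqref{Sigma}, the terms involving $\sigma$ are those subtracted in \eqref{W}, up to $o(1)$. Thus
\begin{equation}\label{W2}
W=\frac1{4\pi}\int\big(|E'|^2-|E|^2\big)+\Big(\sum_{\text{pairs in }X'}g_0-\sum_{\text{pairs in }X}g_0\Big)-\frac1\beta\sum_{z\in X}\log\det D\Phi(z)+o(1).
\end{equation}

\emph{The Jacobian.} By \eqref{push}, $|\log\det D\Phi|\le C(b_c+s_c+b_{c'}+s_{c'})\circ\Phi$. By regularity, its sum over $X$ is $O(\kappa)$.

\emph{The field.} By \eqref{push},
\[
\nu_N+\Sigma-\sigma=\Phi_\#\nu_N+(\delta_x-b_c)-(\delta_{\Phi y}-b_{c'}).
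\]
We smooth this by $\varrho$, pull it back by $\Phi$, and write the result as a divergence. With $t=z-z'$, a Taylor expansion gives
\[
\varrho(\Phi z-\Phi z')\det D\Phi(z)=\varrho(t)+\dv_t\big(\varrho(t)Du(z')t\big)+O(\mathsf a(z')^3).
\]
As a function of $z$, the remainder has mean zero and is supported within a bounded distance of $z'$. It is therefore the divergence of a field of size $O(\mathsf a(z')^3)$ with the same support property. Likewise, the two neutral terms near $c$ and $c'$ are divergences of fields bounded by $C_\kappa$ and supported within distance $CL$ of these points. So the pull-back equals $-\frac1{2\pi}\dv V$ for a field
\[
V=E+Du\,P+O_\kappa\big(\mathsf a^3(1+n)\big),
\]
and $V=E$ outside a bounded neighbourhood of the support of $u$.

The Piola transform $(D\Phi\,V/\det D\Phi)\circ\Phi^{-1}$ has the same divergence as $E'$. Among square-integrable fields with a given divergence, the gradient has the least norm. Expanding to first order in $Du$, we obtain
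\[
\int|E'|^2\le\int\frac{|D\Phi\,V|^2}{\det D\Phi}\le\int|E|^2+\int Du:\big(2E\otimes E-|E|^2\mathrm{Id}+2E\otimes P\big)+C_\kappa\int\mathsf a^3\mathsf e .
\]

\emph{The pairs.} We have $|\nabla^jg_0(t)|\le C|t|^{-j}$ for $j=1,2$. Since $D\Phi$ is uniformly positive definite, the segment from $t=z_i-z_j$ to $\Phi z_i-\Phi z_j$ stays at distance at least $|t|/C$ from $0$. Hence
\[
g_0(\Phi z_i-\Phi z_j)-g_0(t)=\nabla g_0(t)\cdot Du(z_i)t+O(\mathsf a(z_i)^3),
\]
and both terms vanish unless $|t|\le C$. Replacing $Du(z_i)$ by $(\varrho*Du)(z_i)$ causes an error of the same order. The sum of all these errors is $O(\int\mathsf a^3\mathsf e)$.

Removing $\Phi y$ lowers the pair energy, since $g_0\ge0$. Inserting $x$ raises it by at most $\sum_jg_0(x-\Phi z_j)$. The average of this sum over $x\in B(c,1)$ is $O(\kappa)$, so it is $O(\kappa)$ for at least half of these points.

For such $x$, \eqref{W2} gives $W\le\int Du:\mathsf T+C_\kappa+o(1)$. The integral is at most $2\kappa$ because $c$ and $c'$ are good.
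\end{proof}

\subsection{End of the proof}

We return to the original units. Given $\delta$, choose $\kappa$ so large that \eqref{bad} has the following consequence for every small $r$ and all large $N$. In each of the discs $\frac12D$ and $\frac12D'$, with the same centres and half the radii, at least half of the points are good with probability at least $1-\delta/2$.

Given $M$, take $r$ so small that each of these two sets must contain $M$ points at mutual distances at least $10r$. Call them $c_i$ and $c_i'$, and pass to a subsequence along which they converge. Section~\ref{sec:move} provides $\Omega_i$, $\sigma_i$ and $\Lambda_i^\pm$, together with \eqref{jump} and the upper bound on the rates.

With probability at least $1-\delta$, both $c_i$ and $c_i'$ are good. On this event, Lemma~\ref{lem:cost} and the tightness of $\nu_N$ show that $\Lambda_i^+\ge\frac\pi2e^{-\beta(C_\kappa+1)}$, outside an event of vanishing probability. This constant depends only on $\delta$. \qed

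\appendix
\section{Explicit computation of the Gaussian integral}

\begin{lemma}\label{lem:Ip}
With $q=e^{-2\tau}$, the integral \eqref{Ip} satisfies $|I_p|=\prod_{k\ge1}(1-q^k)^p/(1-q^{pk})$.
\end{lemma}

\begin{proof}
We work in $H^{1/2}(\Gamma_0)$ modulo constants, with the antisymmetric form $\{f,f'\}=\frac1{2\pi i}\oint_{\Gamma_0}f\,df'$. Let $\Pi_+$ and $\Pi_-=1-\Pi_+$ be the Cauchy projections onto the functions holomorphic inside and outside $\Gamma_0$. The form vanishes on the range of each. Let $\Pi_\pm^0$ be the projections onto the spans of $w^k$ with $\pm k\ge1$. Since $\Gamma_0$ is analytic, $\Pi_+-\Pi_+^0$ has a smooth kernel and is of trace class.

The field $\nu^0$ is neutral on $\overline A$ and on $\overline B$. So in the interior of $K$ we have $g*\nu^0=-\operatorname{Re}F$ for a single-valued holomorphic function $F$. Modulo constants,
\[
\Pi_-F(z)=\ip{\chi_A\nu^0}{\log(z-\cdot)},\qquad\Pi_+F(z)=\ip{\chi_B\nu^0}{\ell(z,\cdot)}.
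\]
Let $F^i$ correspond to $\nu^{0,i}$. Cauchy's formula gives $\mathcal L(\nu^{0,j},\nu^{0,i})=\{\Pi_+F^i,\Pi_-F^j\}$.

Put $\mathbf F=(F^1,\dots,F^p)$, and let $\mathsf S$ be the cyclic shift $(\mathsf S\mathbf F)^i=F^{i+1}$. The exponent in \eqref{Ip} is $\frac m2\{\mathbf F,\mathsf Q\mathbf F\}$, where
\[
\mathsf Q=(\mathsf S-1)\Pi_--(\mathsf S^{-1}-1)\Pi_+
\]
and the form $\{\cdot,\mathsf Q\,\cdot\}$ is symmetric. The formula for the Gaussian integral of a quadratic form gives
\begin{equation}\label{det}
I_p^{-2}=\det(1-\mathsf C\mathsf Q),\qquad\text{where}\quad\mathsf Cf=m\,\E\big[F\,\{F,f\}\big].
\end{equation}

We now compute $\mathsf C$. Write $w=w(z)$ and $w'=w(z')$. By \eqref{dec}, and modulo functions of one variable, the covariance of $g*\nu^0$ in $K$ is
\[
\tfrac1{2m}\big(g(z-z')-G_K(z,z')-\tau^{-1}\log|w|\log|w'|\big),
\]
where $G_K$ is the Dirichlet Green function. For $|w|<|w'|$, it has the expansion
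\[
G_K=-\frac{(\tau+\log|w|)\log|w'|}\tau+\sum_{k\ge1}\frac{(|w|^k-q^k|w|^{-k})(|w'|^{-k}-|w'|^k)}{k(1-q^k)}\cos\Big(k\arg\frac w{w'}\Big).
\]
Applying $\partial_z\partial_{z'}$, we find
\[
m\,\partial_z\partial_{z'}\E[F(z)F(z')]=\partial_z\partial_{z'}\Big(-\log(z'-z)-\sum_{k\ne0}\frac{(w/w')^k}{k(1-q^k)}\Big).
\]
Integrating in $z'$ against $df$, along a contour which surrounds $z$, gives $\mathsf C=\Pi_+-\mathsf D$, where $\mathsf Dw^k=w^k/(1-q^k)$.

On the eigenspace where $\mathsf S=\omega=e^{it}$, we check separately on the ranges of $\Pi_+$ and $\Pi_-$ that
\[
1-\mathsf C\mathsf Q=\big(1+(\omega-1)\mathsf D\big)e^{-it\Pi_+}=\Big[\big(1+(\omega-1)\mathsf D\big)e^{-it\Pi_+^0}\Big]\Big[e^{it\Pi_+^0}e^{-it\Pi_+}\Big].
\]
The first bracket is diagonal in the basis $w^k$. For $k\ge1$, its eigenvalues on $w^{k}$ and $w^{-k}$ are $\frac{1-\bar\omega q^k}{1-q^k}$ and $\frac{1-\omega q^k}{1-q^k}$.

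Differentiating in $t$ shows that the second bracket has determinant $e^{it\Tr(\Pi_+^0-\Pi_+)}$. This equals $1$ at $t=2\pi$, so the trace is an integer and the determinant has modulus one. Taking the product over the $p$-th roots of unity in \eqref{det} gives
\[
|I_p|^{-2}=\prod_{k\ge1}\prod_{\omega^p=1}\frac{|1-\omega q^k|^2}{(1-q^k)^2}=\prod_{k\ge1}\frac{(1-q^{pk})^2}{(1-q^k)^{2p}}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACC} Y. Ameur, C. Charlier, J. Cronvall, The two-dimensional Coulomb gas: fluctuations through a spectral gap, Arch. Ration. Mech. Anal. (2025).
\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau, The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem, Adv. Theor. Math. Phys. 23 (2019).
\bibitem{BG} G. Borot, A. Guionnet, Asymptotic expansion of matrix models in the multi-cut regime, Forum Math. Sigma 12 (2024).
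\bibitem{BL} J. Boursier, T. Lebl\'e, Existence of a fluid phase for the two-dimensional one-component plasma, arXiv:2611.17174.
\bibitem{CHM} D. Chafa\"i, A. Hardy, M. Ma\"ida, Concentration for Coulomb gases and Coulomb transport inequalities, J. Funct. Anal. 275 (2018).
\bibitem{CE} L. Charles, B. Estienne, Entanglement entropy and Berezin--Toeplitz operators, Comm. Math. Phys. 376 (2020).
\bibitem{CW} Z. Cheng, R. Wen, S. Gopalakrishnan, R. Vasseur, A. C. Potter, Universal structure of measurement-induced information in many-body ground states, Phys. Rev. B 109 (2024).
\bibitem{DRR} J. Dubail, N. Read, E. H. Rezayi, Edge-state inner products and real-space entanglement spectrum of trial quantum Hall states, Phys. Rev. B 86 (2012).
\bibitem{FL} M. Fenzl, G. Lambert, Precise deviations for disk counting statistics of invariant determinantal processes, Int. Math. Res. Not. (2022).
\bibitem{GP} S. Ghosh, Y. Peres, Rigidity and tolerance in point processes: Gaussian zeros and Ginibre eigenvalues, Duke Math. J. 166 (2017).
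\bibitem{Jo} K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, Duke Math. J. 91 (1998).
\bibitem{KP} A. Kitaev, J. Preskill, Topological entanglement entropy, Phys. Rev. Lett. 96 (2006), 110404.
\bibitem{La} R. B. Laughlin, Anomalous quantum Hall effect: an incompressible quantum fluid with fractionally charged excitations, Phys. Rev. Lett. 50 (1983).
\bibitem{Le} T. Lebl\'e, DLR equations, number-rigidity and translation-invariance for the two-dimensional one-component plasma, preprint (2024).
\bibitem{LS} T. Lebl\'e, S. Serfaty, Fluctuations of two dimensional Coulomb gases, Geom. Funct. Anal. 28 (2018).
\bibitem{LSS} H. Leschke, A. V. Sobolev, W. Spitzer, Asymptotic growth of the local ground-state entropy of the ideal Fermi gas in a constant magnetic field, Comm. Math. Phys. 381 (2021).
\bibitem{LW} M. Levin, X.-G. Wen, Detecting topological order in a ground state wave function, Phys. Rev. Lett. 96 (2006), 110405.
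\bibitem{LH} H. Li, F. D. M. Haldane, Entanglement spectrum as a generalization of entanglement entropy, Phys. Rev. Lett. 101 (2008), 010504.
\bibitem{OT} K. Ohmori, Y. Tachikawa, Physics at the entangling surface, J. Stat. Mech. (2015).
\bibitem{OA} OpenAI, A two-dimensional area law from a global spectral gap, preprint (2026), github.com/openai/math.
\bibitem{QKL} X.-L. Qi, H. Katsura, A. W. W. Ludwig, General relationship between the entanglement spectrum and the edge state spectrum of topological quantum states, Phys. Rev. Lett. 108 (2012).
\bibitem{Ra} M. A. Rajabpour, Post-measurement bipartite entanglement entropy in conformal field theories, Phys. Rev. B 92 (2015).
\bibitem{SS} E. Sandier, S. Serfaty, 2D Coulomb gases and the renormalized energy, Ann. Probab. 43 (2015).
\bibitem{SW} S. Schraven, S. Warzel, Fractional quantum Hall states: infinite matrix product representation and its implications, arXiv:2601.12165.
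\bibitem{Sh} M. Shcherbina, Fluctuations of linear eigenvalue statistics of $\beta$ matrix models in the multi-cut regime, J. Stat. Phys. 151 (2013).
\bibitem{Ste} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.
\bibitem{St} A. Sterdyniak, A. Chandran, N. Regnault, B. A. Bernevig, P. Bonderson, Real-space entanglement spectrum of quantum Hall states, Phys. Rev. B 85 (2012).
\bibitem{ZM} M. P. Zaletel, R. S. K. Mong, Exact matrix product states for quantum Hall wave functions, Phys. Rev. B 86 (2012).
\end{thebibliography}

\end{document}
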